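\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\dd}{\,{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\RR}{\mathbb R}
\DeclareMathOperator{\meas}{meas}
\def\le{\leqslant}
\def\ge{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Extreme values of the remainder in Weyl's law]
{Extreme values of the remainder in Weyl's law on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every closed oriented surface of negative curvature the remainder in Weyl's law is
$\Omega_\pm\big(\sqrt{\log\lambda\,\log\log\log\lambda/\log\log\lambda}\,\big)$.
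In variable curvature this improves the bound of Jakobson-Polterovich-Toth \cite{JPT} by a power of $\log\lambda$.
In constant curvature it improves the general bound of Selberg and Hejhal \cite{Hejhal}.
\end{abstract}
\maketitle

\section{Introduction}

The eigenvalues of a negatively curved surface are tied to its closed geodesics much as the zeros of the Riemann $\zeta$-function are tied to the primes.
Under this analogy the remainder in Weyl's law corresponds to the argument of $\zeta(\tfrac12+\ii t)$, and it is a classical problem to find how large it must be.
Hejhal's book \cite{Hejhal} treats the case of constant curvature, and \cite{JPT} surveys the general case.

This paper concerns lower bounds which hold for every metric of negative curvature.
We first fix the notation.
Let $M$ be a smooth, closed, connected and oriented Riemannian surface of area $|M|$, whose curvature $K$ satisfies
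\begin{equation}\label{pinch}
-\kappa_2^2\le K\le -\kappa_1^2
\qquad (0<\kappa_1\le \kappa_2).
\end{equation}
Write the eigenvalues of the Laplacian $\Delta$ as $\lambda_j^2$ with $0=\lambda_0<\lambda_1\le\cdots$, and put
\begin{equation}\label{defR}
N(\lambda):=|\{j:\lambda_j\le\lambda\}|,
\qquad
R(\lambda):=N(\lambda)-\frac{|M|}{4\pi}\lambda^2
\qquad(\lambda\ge 0).
\end{equation}
We set $N(\lambda)=R(\lambda)=0$ for $\lambda<0$, and we write $\log_2=\log\log$ and $\log_3=\log\log\log$.

Closed geodesics $\gamma$ are oriented and need not be primitive.
Let $\ell_\gamma$ be the length of $\gamma$ and $\ell_\gamma^\sharp$ its primitive length.
The linearized Poincar\'e map of $\gamma$ has eigenvalues $\Lambda_\gamma^{\pm1}$ with $\Lambda_\gamma>1$.
We call $\Lambda_\gamma$ the multiplier of $\gamma$, and define
\begin{equation}\label{defw}
w_\gamma:=\frac{\ell_\gamma^\sharp}{\ell_\gamma}\cdot\frac{1}{\Lambda_\gamma^{1/2}-\Lambda_\gamma^{-1/2}}\cdot
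\end{equation}

\subsection{Bounds for $R(\lambda)$ and its extreme values}\

\vskip 1mm

B\'erard \cite{Berard} proved that $R(\lambda)\ll\lambda/\log\lambda$.
In the other direction, when $K=-1$, Selberg and Hejhal \cite[Chapter 2]{Hejhal} obtained
\begin{equation}\label{SH}
R(\lambda)=\Omega_\pm\bigg(\sqrt{\frac{\log\lambda}{\log_2\lambda}}\,\bigg);
\end{equation}
see also Randol \cite{Randol}.
On certain arithmetic surfaces the high multiplicities in the length spectrum give the much larger bound $\Omega(\lambda^{1/2}/\log\lambda)$ (see \cite{Hejhal}).
For a general hyperbolic surface we know of no improvement on \eqref{SH}.

Variable curvature was treated by Jakobson, Polterovich and Toth \cite{JPT}.
Let $\mathcal H$ be the function on the unit tangent bundle $SM$ which gives the geodesic curvature of the unstable horocycle.
Let $P$ denote the topological pressure for the geodesic flow, and $h_{\rm top}=P(0)$ its entropy.
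Combining a wave trace formula for long times with Dirichlet's box principle, they showed that for every $\varepsilon>0$
\begin{equation}\label{JPTbound}
R(\lambda)=\Omega\big((\log\lambda)^{\theta_M-\varepsilon}\big),
\qquad
\theta_M:=\frac{P(-\mathcal H/2)}{h_{\rm top}}\ge\frac{\kappa_1}{2\kappa_2}\cdot
\end{equation}
The function $s\mapsto P(-s\mathcal H)$ is convex and vanishes at $s=1$, so that $\theta_M\le\tfrac12$.
Equality forces the Liouville measure to have maximal entropy, and then $K$ is constant by a theorem of Katok \cite{Katok}.
Thus \eqref{JPTbound} falls short of \eqref{SH} by a power of $\log\lambda$ on \textit{every} surface of non-constant curvature.

This leaves two questions.
Does the exponent $\tfrac12$ hold for all negatively curved surfaces?
Can \eqref{SH} be improved without any arithmetic assumption?
The following theorem answers both affirmatively.

\begin{theorem}\label{thm1}
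There is an absolute constant $c>0$ with the following property.
Let $M$ satisfy \eqref{pinch}, let $0<\beta<1$ and let $T\ge T_0(M,\beta)$.
Then, for each choice of sign, at least $T^{\beta}$ of the intervals $[n,n+1)\subset[0,T]$ with $n\in\mathbb Z$ contain a point $\lambda$ such that
\begin{equation}\label{main}
\pm R(\lambda)\ge c\,\frac{\kappa_1^2}{\kappa_2^2}\sqrt{(1-\beta)\frac{\log T\,\log_3T}{\log_2T}}\cdot
\end{equation}
\end{theorem}

\begin{corollary}\label{cor1}
On every closed oriented surface of negative curvature, we have
$$
R(\lambda)=\Omega_\pm\bigg(\sqrt{\frac{\log\lambda\,\log_3\lambda}{\log_2\lambda}}\,\bigg).
$$
\end{corollary}

\begin{remark}
(i)
Corollary \ref{cor1} replaces $\theta_M$ by $\tfrac12$ in \eqref{JPTbound} and gives both signs.
\par
(ii)
When $K=-1$, it gains the factor $\sqrt{\log_3\lambda}$ over \eqref{SH}.
The same bound follows for the argument of the Selberg zeta function at $\tfrac12+\ii t$, which equals $\pi R\big((t^2+\tfrac14)^{1/2}\big)+O(1)$ away from the zeros.
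\par
(iii)
For the argument of $\zeta(\tfrac12+\ii t)$, this order of magnitude was reached under the Riemann Hypothesis by Bondarenko and Seip \cite{BS2}, and with both signs by Chirre and Mahatab \cite{CM}.
\par
(iv)
We do not determine the true order of $R(\lambda)$, which is expected to depend on the surface.
\end{remark}

\subsection{A resonance theorem for arbitrary frequencies}\

\vskip 1mm

After smoothing, $\pi R(\lambda)$ is close to a truncation of $\sum_\gamma w_\gamma\sin(\lambda\ell_\gamma)$.
The loss in \eqref{JPTbound} comes from aligning the phases of all geodesics up to a given length, most of which have very small weight.
We select the geodesics by their multipliers instead.
For every $M$ the multipliers of the primitive geodesics have the same asymptotic density as the primes, by the time change which Parry \cite{Parry} calls synchronisation.

To go beyond \eqref{SH}, we replace the box principle by the resonance method of Soundararajan \cite{Sound}, with long resonators as in Aistleitner \cite{Aistleitner} and Bondarenko-Seip \cite{BS1, BS2}.
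Our frequencies $\ell_\gamma$ are not determined by the weights, and they may coincide or satisfy any linear relations.
We therefore need a version of the method which assumes nothing about them.

\begin{theorem}\label{thm2}
Let $F(t)=\sum_{1\le j\le n}a_j\cos(t\ell_j)$ with $a_j\ge0$ and $\ell_j\in\RR$.
For $p_1,\dots,p_n\in[0,\tfrac12]$ and $0<\sigma<1$, put
$$
A:=\sum_j a_j,
\qquad
W:=\sum_j a_j\sqrt{p_j(1-p_j)},
\qquad
Z:=\prod_j\big(p_j^{1-\sigma}+(1-p_j)^{1-\sigma}\big).
$$
If $W>0$, then for every $T>0$ we have
$$
\meas\big\{t\in[0,T]:F(t)\ge\tfrac12W\big\}
\ge T\,Z^{-1/\sigma}\Big(\frac{W}{16A}\Big)^{2+1/\sigma}.
$$
\end{theorem}

The proof merges nearby frequencies of the resonator in the $\ell^2$ sense, a device taken from \cite{Aistleitner, BS1}.
Our choice of the $p_j$ in Section 5 is modelled on the resonator of \cite{BS1}.

In what follows, $C$ denotes a positive constant depending on $M$, which may change from line to line.
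Implied constants may depend on $M$, on $\beta$ and on the test functions that we fix.
For a function $k$ on $\RR$ and $L>0$, we write
$$
\widehat k(t):=\int_{\RR}k(u)\ee^{\ii tu}\dd u,
\qquad
k_L(u):=Lk(Lu).
$$

\vskip 8mm

\section{Some lemmas}

Here we collect what we need about closed geodesics and about the wave kernel.
We fix a sufficiently small $\delta\in(0,1]$, depending on $M$, such that $\ell_\gamma>2\delta$ for all $\gamma$.

\subsection{Closed geodesics ordered by their multipliers}\

\vskip 1mm

\begin{lemma}\label{lem2.1}
{\rm (i)}
We have $\kappa_1\ell_\gamma\le\log\Lambda_\gamma\le\kappa_2\ell_\gamma$ for all $\gamma$.
\par
{\rm (ii)}
If $\gamma_1,\gamma_2,\dots$ are the primitive closed geodesics, listed by increasing multiplier, then $\Lambda_{\gamma_n}\sim n\log n$ as $n\to\infty$.
\par
{\rm (iii)}
For $L\ge1$, we have
$$
\sum_{\ell_\gamma\le L}1\ll\ee^{\kappa_2L},
\qquad
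\sum_{\ell_\gamma\le L}w_\gamma\ll\ee^{\kappa_2L/2}.
$$
\end{lemma}

\begin{proof}
Along a geodesic, $\mathcal H$ is the logarithmic derivative of the unstable Jacobi field.
Hence $\int_\gamma\mathcal H=\log\Lambda_\gamma$.
Comparison for the Riccati equation gives $\kappa_1\le\mathcal H\le\kappa_2$, and (i) follows.

For (ii) we use the prime orbit theorem of Parry and Pollicott \cite{PP}, applied to a H\"older time change of the geodesic flow (see also \cite{Sambarino} for this form).
It states that if $f>0$ is H\"older continuous on $SM$ and $P(-f)=0$, then
\begin{equation}\label{POT}
\Big|\Big\{\gamma\text{ primitive}:\int_\gamma f\le x\Big\}\Big|\sim\frac{\ee^x}{x}
\qquad(x\to\infty).
\end{equation}
The weak mixing required in \cite{PP} is automatic here.
Indeed, a non-constant continuous eigenfunction of the new flow would give a class in $H^1(SM,\RR)\simeq H^1(M,\RR)$ which is positive both on a closed geodesic and on its reverse.
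The function $\mathcal H$ is H\"older continuous, and $P(-\mathcal H)=0$ by Bowen and Ruelle \cite{BR}.
So \eqref{POT} shows that the number of primitive $\gamma$ with $\Lambda_\gamma\le X$ is asymptotic to $X/\log X$, which is equivalent to (ii).

Adding the iterates, we see that $O(X)$ closed geodesics have $\Lambda_\gamma\le X$.
By (i) we have $w_\gamma\ll\Lambda_\gamma^{-1/2}$, and $\ell_\gamma\le L$ implies $\Lambda_\gamma\le\ee^{\kappa_2L}$.
Partial summation now gives (iii).
\end{proof}

\subsection{The wave kernel on the universal cover}\

\vskip 1mm

Write $M=\Gamma\backslash\widetilde M$, where $\widetilde M$ is the universal cover.
For $x,x'\in\widetilde M$, let $r=r(x,x')$ be their distance.
Let $J=J(x,x')$ be the value $Y(r)$ of the solution of
\begin{equation}\label{Jacobi}
Y''+KY=0
\end{equation}
along the geodesic from $x$ to $x'$ with $Y(0)=0$ and $Y'(0)=1$.
Then $r\le J\ll\ee^{\kappa_2r}$.

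Let $E(t,x,x')$ be the kernel of $\cos(t\sqrt\Delta)$ on $\widetilde M$.
We quote the Hadamard parametrix with exponential bounds.
It is due to B\'erard \cite{Berard}; see also \cite[Chapter 3]{Sogge}, and \cite{Keeler} for derivatives in all the variables.

\begin{lemma}\label{lem2.2}
There are smooth functions $v_0,\dots,v_{n_0}$ on $\widetilde M\times\widetilde M$, with $v_0=(r/J)^{1/2}$ and $v_n\ll\ee^{Cr}$, such that for $t>0$
$$
E(t,x,x')=\frac1{2\pi}\sum_{0\le n\le n_0}v_n(x,x')\,\partial_t(t^2-r^2)_+^{n-1/2}+\mathcal E(t,x,x').
$$
Here $\mathcal E$ is of class $C^1$, vanishes for $r>t$, and satisfies $|\mathcal E|+|\partial_t\mathcal E|\ll\ee^{Ct}$.
Moreover, for $r\ge\delta$, each covariant derivative of $r$ and of $J$ with respect to $(x,x')$ is $O(\ee^{Cr})$, with constants depending on its order.
\end{lemma}

Only the first term of the parametrix will matter.

\begin{lemma}\label{lem2.3}
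Let $L\ge1$, $\lambda\ge1$, and let $\chi$ be a smooth function supported in $[\delta,L]$.
Then $\int\chi(t)\ee^{\ii\lambda t}E(t,x,x')\dd t$ vanishes for $r>L$, and for $r\le L$ it equals
$$
\ee^{-\ii\pi/4}\sqrt{\frac{\lambda}{8\pi J}}\,\chi(r)\ee^{\ii\lambda r}
+O\big(\|\chi\|_{C^4}\,\ee^{CL}\lambda^{-1/2}\big).
$$
The main term is read as $0$ when $r<\delta$.
\end{lemma}

\begin{proof}
If $b$ is smooth on $[0,\infty)$ and vanishes beyond $L$, then
\begin{equation}\label{endpoint}
\int_0^\infty\ee^{\ii\lambda u}u^{-1/2}b(u)\dd u
=\ee^{\ii\pi/4}\sqrt{\frac\pi\lambda}\,b(0)+O\big(\|b\|_{C^3}L^2\lambda^{-3/2}\big).
\end{equation}
To see this, write $b(u)=b(0)\ee^{-u}+ub_1(u)$.
The first part contributes $b(0)\sqrt\pi(1-\ii\lambda)^{-1/2}$.
For the second part, estimate trivially on $[0,1/\lambda]$ and integrate by parts twice on $[1/\lambda,\infty)$.

Now we have
$$
\int\chi(t)\ee^{\ii\lambda t}\partial_t(t^2-r^2)_+^{n-1/2}\dd t
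=-\ee^{\ii\lambda r}\int_0^\infty\ee^{\ii\lambda u}u^{-1/2}b(u)\dd u
$$
with $b(u)=(\ii\lambda\chi+\chi')(r+u)\,u^n(2r+u)^{n-1/2}$.
Since $\delta\le r+u\le L$ on the support of $b$, we have $\|b\|_{C^3}\ll\lambda L^{C}\|\chi\|_{C^4}$.
For $n\ge1$ we have $b(0)=0$, so by \eqref{endpoint} these terms go into the error.
For $n=0$, the part $\ii\lambda\chi(r)(2r)^{-1/2}$ of $b(0)$ gives the main term after multiplication by $v_0/(2\pi)$, and the rest goes into the error.
One integration by parts shows that $\mathcal E$ contributes $O(\|\chi\|_{C^1}\ee^{CL}\lambda^{-1})$.
\end{proof}

\vskip 8mm

\section{Proof of Theorem \ref{thm2}}

We shall construct a probability measure on $\RR$ for which $F$ has mean at least $W$, and then show that this measure cannot concentrate on a small set.
Put
$$
\varepsilon:=W/A\le\tfrac12,
\qquad
U:=\tfrac15\sqrt\varepsilon\,T.
$$
Let $\phi(x):=U^{1/2}\cos(\pi Ux/2)$ for $|x|\le1/U$, and $\phi(x):=0$ otherwise.
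Then $\|\phi\|_2=1$ and $\|\phi'\|_2=\pi U/2$.
For $\omega\in\{0,1\}^n$ write
$$
\nu(\omega):=\prod_{\omega_j=1}p_j\prod_{\omega_j=0}(1-p_j),
\qquad
\ell(\omega):=\sum_j\omega_j\ell_j,
$$
and define
\begin{equation}\label{defg}
g(x):=\Big(\sum_\omega\nu(\omega)\,\phi\big(x-\ell(\omega)\big)^2\Big)^{1/2},
\qquad
\dd\mu(t):=\frac1{2\pi}|\widehat g(t)|^2\dd t.
\end{equation}
As $\|g\|_2=1$, Plancherel's theorem shows that $\mu$ is a probability measure and that
$$
\int\cos(t\ell)\dd\mu(t)=\int g(x)g(x+\ell)\dd x
\qquad(\ell\in\RR).
$$

Fix $j$ and let $G_j(x):=\sum_{\omega:\,\omega_j=0}\nu(\omega)\phi(x-\ell(\omega))^2$, so that $\int G_j=1-p_j$.
Keeping in \eqref{defg} only the terms with $\omega_j=0$, or only those with $\omega_j=1$, we get
$$
g(x)^2\ge G_j(x),
\qquad
g(x+\ell_j)^2\ge\frac{p_j}{1-p_j}G_j(x).
$$
Hence $\int\cos(t\ell_j)\dd\mu(t)\ge\sqrt{p_j(1-p_j)}$, and so $\int F\dd\mu\ge W$.
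Since $F\le A$ everywhere, it follows that
\begin{equation}\label{muB}
\mu\big(\{t:F(t)\ge\tfrac12W\}\big)\ge\tfrac12\varepsilon.
\end{equation}

The function $g$ is the Euclidean norm of a compactly supported Lipschitz vector function.
It is therefore Lipschitz, and $g'(x)^2\le\sum_\omega\nu(\omega)\phi'(x-\ell(\omega))^2$ almost everywhere.
Thus
$$
\mu(\{t:|t|>T\})\le\frac{\|g'\|_2^2}{T^2}\le\frac{\pi^2U^2}{4T^2}\le\frac\varepsilon8\cdot
$$
By \eqref{muB}, the set $B:=\{t\in[-T,T]:F(t)\ge\tfrac12W\}$ satisfies $\mu(B)\ge\tfrac38\varepsilon$.

Next let $Q:=(16Z/\varepsilon)^{1/\sigma}$.
At most $Q$ vectors $\omega$ have $\nu(\omega)\ge1/Q$.
Let $X$ be the union of the intervals $|x-\ell(\omega)|\le1/U$ over these $\omega$, so that $\meas X\le2Q/U$.
Write $g=g_1+g_2$, where $g_1=g$ on $X$ and $g_1=0$ elsewhere.
The Cauchy-Schwarz inequality gives $|\widehat g_1(t)|^2\le2Q/U$ for all $t$, while
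$$
\|g_2\|_2^2\le\sum_{\nu(\omega)<1/Q}\nu(\omega)\le Q^{-\sigma}\sum_\omega\nu(\omega)^{1-\sigma}=Q^{-\sigma}Z=\frac\varepsilon{16}\cdot
$$
From $|\widehat g|^2\le2|\widehat g_1|^2+2|\widehat g_2|^2$ we obtain
$$
\frac{3\varepsilon}8\le\mu(B)\le\frac{2Q}{\pi U}\meas B+\frac\varepsilon8\cdot
$$
Since $F$ is even, we conclude that
$$
\meas\big(B\cap[0,T]\big)\ge\frac{\pi\varepsilon U}{16Q}=\frac{\pi\varepsilon^{3/2}T}{80Q}
\ge T\,Z^{-1/\sigma}\Big(\frac\varepsilon{16}\Big)^{2+1/\sigma}.
$$
This proves Theorem \ref{thm2}.

\vskip 8mm

\section{Local averages of $R(\lambda)$}

In this section we express local averages of $R(\lambda)$ as sums over closed geodesics, uniformly in the length of the sum.

\subsection{Notations and statement of the result}\

\vskip 1mm

We call a function $k$ \textit{admissible} if it is a real Schwartz function and $\widehat k$ is supported in $[-1,1]$.

\begin{proposition}\label{prop4.1}
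There is a constant $C_0=C_0(M)$ such that, for each admissible $k$,
$$
\int_{\RR}R(\lambda+u)k_L(u)\dd u
=\frac1\pi\,{\rm Im}\sum_\gamma w_\gamma\,\widehat k\Big(\frac{\ell_\gamma}L\Big)\ee^{\ii\lambda\ell_\gamma}+O(1)
$$
uniformly for $L\ge1$ and $\lambda\ge\ee^{C_0L}$.
The implied constant depends on $M$ and $k$ only.
\end{proposition}

For the proof we fix an even real Schwartz function $\varrho$ such that $\widehat\varrho=1$ on $[-\delta,\delta]$ and $\widehat\varrho$ is supported in $[-2\delta,2\delta]$.
We shall use the crude bound $N(\lambda)\ll1+\lambda^2$ without comment.

\subsection{Preliminary lemmas}\

\vskip 1mm

The first lemma deals with short times.

\begin{lemma}\label{lem4.1}
For $\lambda\ge1$, we have $(N*\varrho)(\lambda)=\dfrac{|M|}{4\pi}\lambda^2+O(1)$.
\end{lemma}

\begin{proof}
Put $D(\lambda):=\sum_j\varrho(\lambda-\lambda_j)$, so that $(N*\varrho)(\lambda)=\int_{-\infty}^\lambda D$.
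By \cite[Proposition 2.1]{DG}, the function $D$ decreases rapidly as $\lambda\to-\infty$, and
$$
D(\lambda)=d_0\lambda+d_1+d_2\lambda^{-1}+O(\lambda^{-2})
\qquad(\lambda\to+\infty)
$$
for some constants $d_0,d_1,d_2$.
Let $\Phi^t(u):=\ee^{-tu^2}$.
As $t\to0^+$, the expansion above gives
$$
\int_{\RR}D(\lambda)\Phi^t(\lambda)\dd\lambda=\frac{d_0}{2t}+\frac{d_1}2\sqrt{\frac\pi t}+\frac{d_2}2\log\frac1t+O(1).
$$
The same integral equals $\sum_j(\Phi^t*\varrho)(\lambda_j)$.
Since $\widehat\varrho=1$ near $0$, the difference $\Phi^t*\varrho-\Phi^t$ tends to $0$ in the Schwartz space.
So, by the heat trace expansion \cite{MP}, the integral is
$$
\sum_j\ee^{-t\lambda_j^2}+o(1)=\frac{|M|}{4\pi t}+O(1).
$$
Therefore $d_0=|M|/(2\pi)$ and $d_1=d_2=0$, and the lemma follows by integration.
\end{proof}

The second lemma is the trace formula of Duistermaat and Guillemin \cite{DG} with an error term which is uniform for long times.
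Such a formula was obtained in \cite{JPT} for a particular family of test functions.
We follow the same route and give the proof for general test functions.

\begin{lemma}\label{lem4.2}
Let $L\ge1$, $\lambda\ge1$, and let $\chi$ be a smooth function supported in $[\delta,L]$. Then
$$
\sum_j\int\chi(t)\ee^{\ii\lambda t}\cos(t\lambda_j)\dd t
=\frac12\sum_\gamma\ell_\gamma w_\gamma\chi(\ell_\gamma)\ee^{\ii\lambda\ell_\gamma}
+O\big(\|\chi\|_{C^4}\,\ee^{CL}\lambda^{-1/2}\big).
$$
\end{lemma}

\begin{proof}
We may assume that $\|\chi\|_{C^4}=1$.
The left-hand side is the trace of a smoothing operator, and equals
$$
\int_{\Gamma\backslash\widetilde M}\sum_{\alpha\in\Gamma}\int\chi(t)\ee^{\ii\lambda t}E(t,x,\alpha x)\dd t\dd x.
$$
For each $x$ there are $O(\ee^{CL})$ elements $\alpha$ with $r(x,\alpha x)\le L$.
We apply Lemma \ref{lem2.3} to each of them, noting that $\alpha=1$ has no main term.
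The other conjugacy classes of $\Gamma$ correspond to the closed geodesics $\gamma$, and their centralizers $\Gamma_\alpha$ are cyclic.
Unfolding, we find that the trace is
\begin{equation}\label{unfold}
\ee^{-\ii\pi/4}\sqrt{\frac\lambda{8\pi}}\sum_{\ell_\gamma\le L}I_\gamma+O\big(\ee^{CL}\lambda^{-1/2}\big),
\qquad
I_\gamma:=\int_{\Gamma_\alpha\backslash\widetilde M}\frac{\chi(r)}{\sqrt J}\,\ee^{\ii\lambda r}\dd x,
\end{equation}
where $\alpha$ represents $\gamma$, and $r$ and $J$ are evaluated at $(x,\alpha x)$.

Fix $\gamma$ and write $\ell=\ell_\gamma$, $\Lambda=\Lambda_\gamma$.
In Fermi coordinates $(s,y)$ along the axis of $\alpha$, the metric is ${\rm d}y^2+G(s,y)^2{\rm d}s^2$, where
$$
\partial_y^2G+KG=0,
\qquad
G(s,0)=1,
\qquad
\partial_yG(s,0)=0.
$$
We have $\alpha(s,y)=(s+\ell,y)$, and the strip $0\le s<\ell_\gamma^\sharp$ is a fundamental domain for $\Gamma_\alpha$.
For fixed $s$ put
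$$
f(y):=r\big((s,y),(s+\ell,y)\big),
\qquad
a(y):=\chi(f(y))\,J^{-1/2}\,G(s,y),
$$
so that $I_\gamma=\int_0^{\ell_\gamma^\sharp}\int_{\RR}a(y)\ee^{\ii\lambda f(y)}\dd y\dd s$.

Since $G\ge\cosh(\kappa_1y)$, the metric dominates that of constant curvature $-\kappa_1^2$ in the same coordinates. Therefore
$$
\sinh\big(\tfrac12\kappa_1f(y)\big)\ge\cosh(\kappa_1y)\sinh\big(\tfrac12\kappa_1\ell\big).
$$
It follows that $a$ is supported in the interior of an interval $\mathcal I=[-CL,CL]$.
On $\mathcal I$ we have $2\delta\le f\le\ell+2|y|\ll L$.
The curves $s=\text{const}$ are geodesics of unit speed.
So Lemma \ref{lem2.2} and the equation for $G$ show that the derivatives of $f$ of any fixed order, and those of $a$ of order at most $4$, are $O(\ee^{CL})$ on $\mathcal I$.

The function $f$ is convex, being the distance between two geodesics of $\widetilde M$.
Also $f(0)=\ell$ and $f'(0)=0$.
By the second variation formula, $f''(0)=Y'(\ell)-Y'(0)$, where $Y$ solves \eqref{Jacobi} along the axis from $(s,0)$ to $(s+\ell,0)$ with $Y(0)=Y(\ell)=1$.
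Let $(P_{ij})$ be the matrix which sends the data $(Y,Y')$ of a solution of \eqref{Jacobi} at $0$ to its data at $\ell$.
It has determinant $1$ and trace $\Lambda+\Lambda^{-1}$, and $P_{12}$ is the value $J_0$ of $J$ at $y=0$.
We find $Y'(0)=(1-P_{11})/J_0$ and $Y'(\ell)=(P_{22}-1)/J_0$, whence
\begin{equation}\label{Hessian}
f''(0)=\frac{(\Lambda^{1/2}-\Lambda^{-1/2})^2}{J_0}\gg\ee^{-CL}.
\end{equation}

By the bound on $f'''$, we have $f''\ge\tfrac12f''(0)$ on an interval about $0$ of radius $\gg\ee^{-CL}$.
Convexity then gives $f'(y)/y\gg\ee^{-CL}$ on the whole of $\mathcal I$.
Hence the smooth function $q(y):=2(f(y)-\ell)/y^2$ is $\gg\ee^{-CL}$ on $\mathcal I$, and $z:=y\sqrt{q(y)}$ satisfies ${\rm d}z/{\rm d}y=f'(y)/z\gg\ee^{-CL}$.
Taking $z$ as the variable, we get
$$
\int a(y)\ee^{\ii\lambda f(y)}\dd y=\ee^{\ii\lambda\ell}\int\widetilde a(z)\ee^{\ii\lambda z^2/2}\dd z,
$$
where $\widetilde a$ has compact support and Sobolev norm $\|\widetilde a\|_{H^3}\ll\ee^{CL}$.
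By \eqref{Hessian},
$$
\widetilde a(0)=\frac{a(0)}{\sqrt{f''(0)}}=\frac{\chi(\ell)}{\Lambda^{1/2}-\Lambda^{-1/2}}\cdot
$$
Parseval's formula gives the usual estimate
$$
\int\widetilde a(z)\ee^{\ii\lambda z^2/2}\dd z
=\ee^{\ii\pi/4}\sqrt{\frac{2\pi}\lambda}\,\big\{\widetilde a(0)+O\big(\lambda^{-1}\|\widetilde a\|_{H^3}\big)\big\}.
$$
Integrating over $s$ and recalling \eqref{defw}, we obtain
$$
I_\gamma=\ee^{\ii\pi/4}\sqrt{\frac{2\pi}\lambda}\,\big\{\ell_\gamma w_\gamma\chi(\ell_\gamma)\ee^{\ii\lambda\ell_\gamma}+O\big(\ee^{CL}\lambda^{-1}\big)\big\}.
$$
We insert this in \eqref{unfold} and sum the errors by Lemma \ref{lem2.1}(iii).
\end{proof}

\subsection{Proof of Proposition \ref{prop4.1}}\

\vskip 1mm

The Fourier transform of $\varrho_{L/\delta}$ is $\widehat\varrho(\delta t/L)$, which equals $1$ on $[-L,L]$.
For $t>0$ let
$$
\chi(t):=\frac{\widehat\varrho(\delta t/L)-\widehat\varrho(t)}t\cdot
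$$
This function is supported in $[\delta,2L]$, and $\|\chi\|_{C^4}\ll1$.
The primitive of $\varrho_{L/\delta}-\varrho$ which vanishes at $-\infty$ is
$$
\Theta(u):=\frac1\pi\int_0^\infty\chi(t)\sin(ut)\dd t.
$$
Thus $\big(N*(\varrho_{L/\delta}-\varrho)\big)(\lambda)=\sum_j\Theta(\lambda-\lambda_j)$.
Since $\Theta(u)\ll L|u|^{-4}$, we have $\sum_j\Theta(\lambda+\lambda_j)\ll L\lambda^{-2}$ for $\lambda\ge1$.
Moreover
$$
\Theta(\lambda-\lambda_j)+\Theta(\lambda+\lambda_j)=\frac2\pi\,{\rm Im}\int_0^\infty\chi(t)\ee^{\ii\lambda t}\cos(t\lambda_j)\dd t.
$$
As $\widehat\varrho(\ell_\gamma)=0$ for all $\gamma$, Lemma \ref{lem4.2} yields
$$
\big(N*(\varrho_{L/\delta}-\varrho)\big)(\lambda)=S(\lambda)+O\big(\ee^{CL}\lambda^{-1/2}\big),
\qquad
S(\lambda):=\frac1\pi\sum_\gamma w_\gamma\,\widehat\varrho\Big(\frac{\delta\ell_\gamma}L\Big)\sin(\lambda\ell_\gamma).
$$
The function $\varrho_{L/\delta}$ is even and has integral $1$, and $\int u^2|\varrho_{L/\delta}(u)|\dd u\ll1$.
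So its convolution with $\max(\lambda,0)^2$ is $\lambda^2+O(1)$ for $\lambda\ge1$.
Together with Lemma \ref{lem4.1}, this shows that the difference $V:=R*\varrho_{L/\delta}-S$ satisfies
\begin{equation}\label{Vbound}
V(\lambda)\ll1\quad(\lambda\ge\ee^{C_1L}),
\qquad
V(\lambda)\ll\ee^{C_1L}+\lambda^2\quad(\lambda\in\RR)
\end{equation}
for some $C_1=C_1(M)$.
The second bound is the trivial one, by Lemma \ref{lem2.1}(iii).

If $k$ is admissible, then $k_L*\varrho_{L/\delta}=k_L$, and therefore
$$
\int R(\lambda+u)k_L(u)\dd u=\int S(\lambda+u)k_L(u)\dd u+\int V(\lambda+u)k_L(u)\dd u.
$$
The first integral on the right is exactly the main term of the proposition.
Let $\lambda\ge2\ee^{C_1L}$.
By \eqref{Vbound}, we have $V(\lambda+u)\ll1$ for $|u|\le\lambda/2$, and $V(\lambda+u)\ll u^2$ otherwise.
So the second integral is $O(1)$, and the proposition is proved.

\vskip 8mm

\section{Proof of Theorem \ref{thm1}}

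\subsection{Choice of the kernels and of the parameters}\

\vskip 1mm

Fix, independently of $M$, an even admissible function $\rho$ with $\rho\ge0$, $\widehat\rho\ge0$ and $\widehat\rho(0)=1$.
For instance, $\widehat\rho$ may be a multiple of the convolution square of an even non-negative bump function on $[-\tfrac12,\tfrac12]$.
Fix $\tau\in(0,1)$ such that $\widehat\rho\ge\tfrac12$ on $[0,\tau]$.
The function $k:=-\rho'$ is odd and admissible, and $\widehat k(t)=\ii t\widehat\rho(t)$.

We also need an admissible majorant of $|k|$. Put
$$
k^*(u):=\sup_{|v|\ge|u|-1}|k(v)|,
\qquad
h:=\Big(\int_{-1}^1\rho(u)\dd u\Big)^{-1}k^**\rho.
$$
Since $k^*$ is bounded and decreases rapidly, $h$ is admissible.
Restricting the convolution to $[-1,1]$, we see that $h(u)\ge\sup_{|v|\ge|u|}|k(v)|$.
Consequently
\begin{equation}\label{majorant}
|k_L(u)|\le\eta^{-1}h_{\eta L}(u)
\qquad(u\in\RR,\ L>0,\ 0<\eta\le1).
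\end{equation}
The numbers $\tau$ and $\widehat h(0)$ are absolute constants.

For large $T$, we choose
\begin{equation}\label{parameters}
\vartheta:=\frac{1-\beta}3,
\qquad
m:=\bigg\lfloor\frac{\vartheta\log T}{7\log_3T}\bigg\rfloor,
\qquad
L:=\frac{3\log m}{\tau\kappa_1},
\qquad
\eta:=\frac{\tau\kappa_1}{6\kappa_2}\cdot
\end{equation}
Note that $\eta L=(\log m)/(2\kappa_2)$ and $\ee^{C_0L}\le(\log T)^{C}$.
Define
$$
F(\lambda):=\sum_{\ell_\gamma\le L}a_\gamma\cos(\lambda\ell_\gamma),
\qquad
a_\gamma:=\frac{w_\gamma}\pi\cdot\frac{\ell_\gamma}L\,\widehat\rho\Big(\frac{\ell_\gamma}L\Big)\ge0.
$$
For $\lambda\ge T^{1/2}$, Proposition \ref{prop4.1} and Lemma \ref{lem2.1}(iii) give
\begin{align}
\int R(\lambda+u)k_L(u)\dd u&=F(\lambda)+O(1),
\label{high}
\\
\int R(\lambda+u)h_{\eta L}(u)\dd u&\ll1+\sum_{\ell_\gamma\le\eta L}w_\gamma\ll m^{1/4}.
\label{low}
\end{align}

\subsection{Large values of $F$}\

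\vskip 1mm

\begin{lemma}\label{lem5.1}
Let $W_0:=\tfrac19\eta\sqrt{m/\log m}\,\log_2m$.
For large $T$, the set
$$
\mathcal B:=\big\{\lambda\in[T^{1/2},\tfrac12T]:F(\lambda)\ge\tfrac12W_0\big\}
$$
has measure at least $\tfrac14T^{1-\vartheta}$.
\end{lemma}

\begin{proof}
Let $\gamma_n$ be as in Lemma \ref{lem2.1}(ii).
For $\ee m<n\le m^2$ and large $m$, we have
$$
m\le\Lambda_{\gamma_n}\le4n\log m\le m^3.
$$
By Lemma \ref{lem2.1}(i) and \eqref{parameters}, this implies $2\eta\le\ell_{\gamma_n}/L\le\tau$.
Since $w_{\gamma_n}\ge\Lambda_{\gamma_n}^{-1/2}$, we get
\begin{equation}\label{an}
a_{\gamma_n}\ge\frac{\eta}{2\pi\sqrt{n\log m}}
\qquad(\ee m<n\le m^2).
\end{equation}

We apply Theorem \ref{thm2} to $F$ with $\sigma:=1/(2\log m)$.
To the geodesic $\gamma_n$ we attach
$$
p_n:=\frac{m}{n\log^2(n/m)}
\qquad(\ee m<n\le m^2),
$$
and to all other geodesics we attach $p=0$.
Then $m^{-2}\le p_n\le1/\ee$.
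Comparison with an integral shows that
\begin{equation}\label{sum}
\sum_{\ee m<n\le m^2}\frac1{n\log(n/m)}=\log_2m+O\Big(\frac1m\Big).
\end{equation}
From \eqref{an} and \eqref{sum} we obtain, for large $m$,
$$
W\ge\sum_{\ee m<n\le m^2}a_{\gamma_n}\sqrt{\frac{p_n}2}
\ge\frac{\eta}{2\sqrt2\,\pi}\sqrt{\frac m{\log m}}\sum_{\ee m<n\le m^2}\frac1{n\log(n/m)}\ge W_0.
$$

Next we bound $Z$.
For $m^{-2}\le p\le1/\ee$ we have $\sigma\log(1/p)\le1$, so that $p^{1-\sigma}\le p+2\sigma p\log(1/p)$.
By concavity, $(1-p)^{1-\sigma}\le1-p+\sigma p$.
Hence
$$
p^{1-\sigma}+(1-p)^{1-\sigma}\le1+3\sigma p\log(1/p).
$$
As $\log(1/p_n)\le2\log(n/m)$, it follows from \eqref{sum} that
$$
\frac{\log Z}\sigma\le6m\sum_{\ee m<n\le m^2}\frac1{n\log(n/m)}=6m\log_2m+O(1).
$$
Finally $W\ge1$, and $A\le m^{C}$ by Lemma \ref{lem2.1}(iii).
Thus $(16A/W)^{2+1/\sigma}\le\ee^{C\log^2m}$.

Theorem \ref{thm2}, applied on $[0,\tfrac12T]$, now shows that $F\ge\tfrac12W_0$ on a subset of measure at least
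$$
\tfrac12T\ee^{-7m\log_2m}\ge\tfrac12T^{1-\vartheta}.
$$
Here we used $\log_2m\le\log_3T$.
Since $1-\vartheta>\tfrac23$, removing $[0,T^{1/2}]$ leaves measure at least $\tfrac14T^{1-\vartheta}$.
\end{proof}

\subsection{End of the proof}\

\vskip 1mm

By \eqref{majorant}, the two kernels
$$
\Psi^\pm:=\eta^{-1}h_{\eta L}\pm k_L
$$
are non-negative.
Both have integral $\widehat h(0)/\eta$, because $k$ is odd.
Let $\lambda\in\mathcal B$.
From \eqref{high} and \eqref{low} we get
$$
\int\pm R(\lambda+u)\Psi^\pm(u)\dd u=F(\lambda)+O(m^{1/4})\ge\tfrac12W_0+O(m^{1/4}).
$$
We have $R(\lambda+u)\ll T^2+u^2$, and $\Psi^\pm(u)\ll_B|u|^{-B}$ for every $B\ge1$ and $|u|\ge1$, uniformly in large $T$.
So the range $|u|>T^\vartheta$ contributes $O(1)$.
Since $m^{1/4}=o(W_0)$, we find for large $T$ that
$$
\int_{|u|\le T^\vartheta}\pm R(\lambda+u)\Psi^\pm(u)\dd u>\tfrac13W_0.
$$
Hence, for each sign, there is a point $\lambda'$ with $|\lambda'-\lambda|\le T^\vartheta$ and
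$$
\pm R(\lambda')\ge\frac{\eta W_0}{3\widehat h(0)}
=\frac{\eta^2}{27\,\widehat h(0)}\sqrt{\frac m{\log m}}\,\log_2m.
$$
By \eqref{parameters}, we have $\eta^2=(\tau/6)^2\kappa_1^2/\kappa_2^2$ and
$$
\sqrt{\frac m{\log m}}\,\log_2m\sim\sqrt{\frac{1-\beta}{21}\cdot\frac{\log T\,\log_3T}{\log_2T}}
\qquad(T\to\infty).
$$
So $\lambda'$ satisfies \eqref{main} with an absolute constant $c>0$.

The interval $[n,n+1)$ containing $\lambda'$ lies in $[0,T]$, because $\vartheta<\tfrac13$.
Each such interval arises from a set of $\lambda\in\mathcal B$ of measure at most $3T^\vartheta$.
By Lemma \ref{lem5.1}, the number of these intervals is at least
$$
\tfrac1{12}T^{1-2\vartheta}=\tfrac1{12}T^{\beta+\vartheta}\ge T^\beta
$$
for large $T$.
This proves Theorem \ref{thm1}.
Corollary \ref{cor1} follows on taking $\beta=\tfrac12$ and letting $T\to\infty$.

\end{document}
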